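\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\E{{\mathbb{E}}}
\def\D{{\mathbb{D}}}
\def\Z{{\mathbb{Z}}}
\newcommand{\dd}{{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Kinetic-type equations with soft collision rates]{Self-similar solutions of kinetic-type equations:\\ soft collision rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Harmonic renewal measure, Kato inequality, kinetic equation, scaling hypothesis, Smoluchowski's coagulation equation, stable law}
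\subjclass[2020]{60F05, 82C40, 45K05}

\begin{abstract}
We study the kinetic-type equation $\partial_t\rho_t+r\rho_t=(r\rho_t)*\rho_t^{*(N-1)}$ for probability measures on $\R^d$. The collision rate $r(v)$ depends on the state and is regularly varying with an arbitrary negative index. We prove that a solution can be rescaled so as to have a non-degenerate limit if and only if $\rho_0$ is attracted, without centering, to a stable law. The limit is a self-similar profile, and such profiles are in one-to-one correspondence with strictly stable laws up to scale. As a special case we obtain the scaling hypothesis, with the domains of attraction conjectured by Menon and Pego [Comm. Pure Appl. Math. 57: 1197--1232, 2004], for Smoluchowski's coagulation equation with the kernel $x^{-a}+y^{-a}$, for every $a>0$. The main tool is a Kato-type inequality for harmonic renewal measures, which turns the equation into an $L^1$ contraction.
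\end{abstract}

\maketitle

\section{Introduction}

Let $\rho_t$ be the law at time $t$ of the state (velocity, mass, wealth) of a particle in a large homogeneous population. Suppose that a particle in state $v\in\R^d$ collides at rate $r(v)$ with $N-1$ independent partners $v_2,\ldots,v_N$ drawn from $\rho_t$, and leaves the collision in the state $A_1v+A_2v_2+\cdots+A_Nv_N$. Here $N\geq2$ is fixed and $(A_1,\ldots,A_N)$ is a random vector of weights. The characteristic function
$$
\phi(t,\xi)=\widehat{\rho_t}(\xi)=\int_{\R^d}e^{i\xi\cdot v}\rho_t(\dd v)
$$
then solves the kinetic-type equation
\begin{equation}\label{eq:general}
\frac{\partial}{\partial t}\phi(t,\xi)+\widehat{r\rho_t}(\xi)=\E\big[\widehat{r\rho_t}(A_1\xi)\,\phi(t,A_2\xi)\cdots\phi(t,A_N\xi)\big].
\end{equation}

The Maxwellian case $r\equiv1$ goes back to Kac \cite{Kac} and is well understood on the real line. For initial laws attracted to a stable law, Bassetti and Ladelli \cite{BL} proved convergence to a self-similar profile when the stable index lies below a critical value. Bogus, Buraczewski and Marynych \cite{BBM} found the normalization at the critical value, and Buraczewski, Kolesko and Meiners \cite{BKM} treated the range above it. These works write the solution as a weighted sum of independent variables placed on the leaves of a random tree, the tree being independent of the variables. That independence is lost once the rate depends on the state, as it does in most physical models. The published results on self-similar asymptotics for such rates mainly concern explicitly solvable models and perturbative regimes, see for instance \cite{ABCLT,CT,MP,MM}.

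The goal of this paper is a limit theory, with no small parameter, for \emph{soft} rates, that is, rates decaying like a power of $|v|$. We take the weights $A_1=\cdots=A_N=1$, so that \eqref{eq:general} reads
\begin{equation}\label{eq:main}
\frac{\partial}{\partial t}\rho_t+r\rho_t=(r\rho_t)*\rho_t^{*m},\qquad m:=N-1 .
\end{equation}
This choice of weights is essential for our method, and we make no claim about other weights. Write $\la f,\rho\ra=\int f\,\dd\rho$. A \emph{solution} on $[0,\infty)$ or on $(0,\infty)$ is a measurable family of probability measures such that $t\mapsto\la r,\rho_t\ra$ is integrable on compact subintervals and \eqref{eq:main} holds after integration over any such subinterval. For bounded $r$ every initial law gives rise to a unique solution, by the Picard--Lindel\"of theorem.

Equation \eqref{eq:main} contains a classical problem. For $N=2$ and laws on $(0,\infty)$ it is, after a change of time, Smoluchowski's coagulation equation
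\begin{equation}\label{eq:smol}
\frac{\dd}{\dd t}\la g,f_t\ra=\frac12\iint\big(g(x+y)-g(x)-g(y)\big)K(x,y)f_t(\dd x)f_t(\dd y)
\end{equation}
with $K(x,y)=r(x)+r(y)$, where $g$ runs over bounded Borel functions. The kernel $x^{-a}+y^{-a}$ is the usual model for clusters that diffuse and coalesce on a surface \cite{Kandel}. The \emph{scaling hypothesis} asserts that solutions to \eqref{eq:smol} with a homogeneous kernel become self-similar, see the survey \cite{Leyvraz}. Menon and Pego \cite{MP} proved it for the solvable kernels $2$, $x+y$ and $xy$, described the domains of attraction in terms of regular variation, and conjectured analogous results for general homogeneous kernels. Ca\~nizo and Throm \cite{CT} proved convergence for small bounded perturbations of the constant kernel, and Lauren\c{c}ot \cite{Lau} proved uniqueness of the profile of finite mass for $2(xy)^{-a}$. For $x^{-a}+y^{-a}$ profiles are known to exist \cite{FL05,NTV}, and a partial uniqueness result for $a<1$ is due to Ca\~nizo and Mischler \cite{CM}. To our knowledge, neither uniqueness nor convergence was known for this kernel for any $a>0$. The formal limit $a=\infty$, in which only the smallest particles are active, is explicitly solvable \cite{BDG,GM,MNP}.

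We now list our assumptions, starting with the initial law. A \emph{L\'evy exponent} is a continuous function $\Psi$ on $\R^d$ such that, for every $u>0$, $e^{-u\Psi}$ is the characteristic function of a law $g_u$. It is \emph{strictly $\gamma$-stable} if $\Psi\not\equiv0$ and $\Psi(s\xi)=s^\gamma\Psi(\xi)$ for all $s>0$; necessarily $\gamma\in(0,2]$, see \cite{Sato}. Put $\phi_0=\phi(0,\cdot)$.
\begin{itemize}
\item[$(H_\gamma)$] There are a strictly $\gamma$-stable exponent $\Psi$ and a positive function $c$ such that
$$
\lim_{s\to\infty}c(s)\big(1-\phi_0(\xi/s)\big)=\Psi(\xi),\qquad\xi\in\R^d.
$$
\end{itemize}
This means that normalized, but not centered, sums of independent variables with law $\rho_0$ have a limit law other than $\delta_0$, see \cite[Chapter XVII]{Feller}. Laws with a finite non-zero mean satisfy $(H_1)$, and centered laws with a finite non-zero second moment satisfy $(H_2)$. Unlike in \cite{BL,BBM}, the attraction need not be normal.

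The assumption on the rate is the following.
\begin{itemize}
\item[$(R)$] The Borel function $r:\R^d\to(0,\infty]$ is finite outside the origin and bounded away from zero on bounded sets, and
$$
r(v)\sim k(v)L(|v|),\qquad|v|\to\infty.
$$
Here $L$ is slowly varying, and $k:\R^d\setminus\{0\}\to(0,\infty)$ is continuous and homogeneous of degree $-a$ for some $a>0$.
\end{itemize}
We set $k(0)=\infty$. Both $(1+|v|)^{-a}$ and $|v|^{-a}$ satisfy $(R)$. Fix a function $b$, regularly varying with index $1/a$, such that
$$
\lim_{t\to\infty}t\,b(t)^{-a}L(b(t))=1 .
$$
If $L\equiv1$ we take $b(t)=t^{1/a}$. Our main result is as follows.

\begin{thm}\label{thm:main}
Assume $(R)$ and let $(\rho_t)_{t\geq0}$ be a solution to \eqref{eq:main} with $\rho_0\neq\delta_0$.
\begin{itemize}
\item[(i)] There is a positive function $s$ such that $\phi(t,\xi/s(t))$ converges, as $t\to\infty$, to the characteristic function of a law other than $\delta_0$ if and only if $(H_\gamma)$ holds for some $\gamma\in(0,2]$.
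\item[(ii)] Under $(H_\gamma)$,
$$
\lim_{t\to\infty}\phi\big(t,\xi/b(t)\big)=w_\infty(\xi),\qquad\xi\in\R^d,
$$
where $w_\infty$ is the characteristic function of a law $\rho_\infty$ that depends only on $N$, $k$ and the ray $\{c\Psi:c>0\}$. This law has a density on the linear span of the support of $g_1$. Moreover, for some $c_\infty>0$,
$$
1-w_\infty(\xi)=(c_\infty+o(1))\Psi(\xi)\quad\text{as }\xi\to0,\qquad\la k,\rho_\infty\ra=\frac{\gamma}{a(N-1)}.
$$
\item[(iii)] The functions $w_\infty(t^{1/a}\xi)$, $t>0$, define a solution to \eqref{eq:main} with $r=k$. Every self-similar solution of this form arises from exactly one ray of strictly stable exponents, and every ray occurs.
\end{itemize}
\end{thm}

On the half-line this confirms the conjecture of \cite{MP} for a family of kernels for which no solution formula is known.

\begin{cor}\label{cor:smol}
Let $a>0$ and $K(x,y)=x^{-a}+y^{-a}$. Let $(f_t)_{t\geq0}$ be measures on $(0,\infty)$ solving \eqref{eq:smol}, with $f_0\neq0$ and $\la1+x^{-a},f_t\ra$ locally bounded. Put $n(t)=\la1,f_t\ra$. The laws $f_t(s(t)\,\dd x)/n(t)$ converge weakly, for some positive function $s$, to a law other than $\delta_0$ if and only if
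\begin{equation}\label{eq:rv}
x\mapsto\int_{(0,x]}y\,f_0(\dd y)\ \text{ is regularly varying at $\infty$ with index $1-\gamma$}
\end{equation}
for some $\gamma\in(0,1]$. In that case $s$ can be chosen regularly varying with index $1/(a+\gamma)$ and such that the limit is a law $F_{a,\gamma}$ depending only on $a$ and $\gamma$. The law $F_{a,1}$ has a finite mean $\bar x$, and if $M=\la x,f_0\ra<\infty$, then for this choice of $s$
$$
s(t)\sim\Big(\frac{(1+a)Mt}{a\bar x}\Big)^{\frac1{1+a}},\qquad n(t)s(t)\to\frac{M}{\bar x}.
$$
\end{cor}

For the existence of solutions to \eqref{eq:smol} with this kernel see \cite{FL06}. The corollary covers the discrete equation, and it shows that the profiles with $\la1+x^{-a},f\ra<\infty$ are exactly the $F_{a,\gamma}$, up to dilations and constant factors.

Our method is not restricted to stable laws. For a L\'evy exponent $\Psi\not\equiv0$ define its harmonic potential measure by
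$$
U_\Psi:=\int_0^\infty g_u\,\frac{\dd u}{u}\qquad\text{on }\R^d\setminus\{0\}.
$$
We call $\Psi$ \emph{admissible} if it is unbounded and $U_\Psi$ has a density with respect to Lebesgue measure on some linear subspace $E$. The next theorem is a L\'evy--Khintchine description of the solutions issuing from $\delta_0$, together with the corresponding limit theorem along subsequences.

\begin{thm}\label{thm:levy}
Let $k$ be as in $(R)$.
\begin{itemize}
\item[(i)] For every admissible $\Psi$, equation \eqref{eq:main} with $r=k$ has exactly one solution $(\rho^\Psi_t)_{t>0}$ such that $c(t)(1-\widehat{\rho^\Psi_t})\to\Psi$ pointwise as $t\downarrow0$, for some positive function $c$. Every solution with $r=k$ on $(0,\infty)$ that consists of absolutely continuous laws and tends to $\delta_0$ as $t\downarrow0$ is of this form.
\item[(ii)] Assume $(R)$ and let $(\rho_t)_{t\geq0}$ solve \eqref{eq:main}. Suppose that $T_n\to\infty$, $c_n>0$, and $c_n(1-\phi_0(\cdot/b(T_n)))$ converges pointwise to an admissible $\Psi$. Then $\phi(tT_n,\xi/b(T_n))\to\widehat{\rho_t^\Psi}(\xi)$ for all $t>0$ and $\xi\in\R^d$.
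\end{itemize}
\end{thm}

The paper proceeds as follows. In Section \ref{sec:rep} we rewrite \eqref{eq:main} as a conservation law for the harmonic renewal measure of $\rho_t$. Section \ref{sec:kato} contains the main new ingredient, a comparison principle for these measures. In Section \ref{sec:conv} we use it to identify the limits of rescaled solutions. The results above are deduced in Section \ref{sec:proof}.

\section{Representation of the solution by harmonic renewal measures}\label{sec:rep}

The transform used in this section was introduced by Gallay and Mielke \cite{GM}, following \cite{BDG}, for models in which only the smallest particles are active. Let $\D=\{z\in\mathbb C:|z|\leq1,\ z^m\neq1\}$ and put
\begin{equation}\label{eq:h}
h(z):=\int_0^z\frac{\dd w}{1-w^m}=\sum_{j\geq0}\frac{z^{mj+1}}{mj+1}=-\frac1m\sum_{\omega^m=1}\omega\log(1-\bar\omega z),\qquad z\in\D.
\end{equation}
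All logarithms are principal. For a probability measure $\rho$ define
$$
H(\rho):=\sum_{j\geq0}\frac{\rho^{*(mj+1)}}{mj+1}\geq\rho .
$$
For $m=1$ this is the harmonic renewal measure of $\rho$, see \cite{GOT}.

We need four properties of $h$. Since $\Re\,(1-\zeta)^{-1}\geq\frac12$ for $|\zeta|\leq1$, $\zeta\ne1$, integration of $h'$ along a segment gives
\begin{equation}\label{eq:mono}
\Re\big[(h(z)-h(w))\overline{(z-w)}\big]\geq\tfrac12|z-w|^2,\qquad z,w\in\D.
\end{equation}
In particular $|z-w|\leq2|h(z)-h(w)|$. The other three properties come from the last expression in \eqref{eq:h}. First, $|h(z)|\to\infty$ as $z^m\to1$, and
\begin{equation}\label{eq:hbound}
|h(\theta z)|\leq C\log\frac4{|1-z^m|},\qquad\theta\in[0,1],\ z\in\D,
\end{equation}
because $2m|1-\theta\bar\omega z|\geq m|1-\bar\omega z|\geq|1-z^m|$. Second, for a real constant $h_0$,
\begin{equation}\label{eq:hat1}
h(z)=-\tfrac1m\log(1-z)+h_0+o(1),\qquad z\to1 .
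\end{equation}
Third, $\Re h(z)=-\frac1m\sum_\omega(\Re\omega)\log|\omega-z|+O(1)$, and so for some $c_0>0$
\begin{equation}\label{eq:hlow}
\inf\{\Re h(z):z\in\D,\ \Re z\geq-c_0\}>-\infty .
\end{equation}

For a Schwartz function $f$ let $\check f$ be given by $f(v)=\int e^{i\xi\cdot v}\check f(\xi)\dd\xi$. Throughout, $Z$ is a standard Gaussian vector in $\R^d$. Recall that $|1-\widehat\rho\,|^{1/2}$ is subadditive \cite[\S7]{BF}.

\begin{lem}\label{lem:H}
Let $\rho\neq\delta_0$ be a probability measure and let $\Psi\not\equiv0$ be a L\'evy exponent.
\begin{itemize}
\item[(i)] The function $\log(4/|1-\widehat\rho^{\,m}|)$ is integrable against every Schwartz function; in particular $\widehat\rho\in\D$ a.e. The measure $H(\rho)$ is locally finite, and $\la f,H(\rho)\ra=\int\check f\,h(\widehat\rho)\,\dd\xi$ whenever $f$ is a Gaussian or belongs to $C_c^\infty(\R^d)$.
\item[(ii)] For $p>0$ there is a constant $C_p$, independent of $\rho$, such that
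$$
\int_{|v|\leq s}|v|^p\,H(\rho)(\dd v)\leq C_ps^p,\qquad s>0 .
$$
\item[(iii)] For $f\in C_c^\infty(\R^d\setminus\{0\})$ we have $\la f,U_\Psi\ra=-\int\check f\log\Psi\,\dd\xi$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\nu=\rho^{*m}\neq\delta_0$ and choose $\varepsilon>0$ with $q=\nu(|v|\geq\varepsilon)>0$. Since $|1-\widehat\nu(\xi)|\geq\int_{|v|\geq\varepsilon}(1-\cos\xi\cdot v)\nu(\dd v)$, Jensen's inequality gives
$$
\log\frac4{|1-\widehat\nu(\xi)|}\leq\log\frac1q+\frac1q\int_{|v|\geq\varepsilon}\log\frac4{1-\cos\xi\cdot v}\,\nu(\dd v).
$$
The integral of the right-hand side over a unit ball is bounded uniformly in the centre of the ball. This proves the first claim. For $\theta<1$ the function $h(\theta\widehat\rho)$ is the Fourier transform of a finite measure, and these measures increase to $H(\rho)$ as $\theta\uparrow1$. The formula for $f\geq0$ follows by monotone and dominated convergence, using \eqref{eq:hbound}. It shows that $H(\rho)$ is locally finite, and the same limit then gives the formula for signed $f$.

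(ii) Since $H(\rho)\leq\sum_{n\geq1}\rho^{*n}/n$, we may take $m=1$. By (i) and subadditivity,
$$
\int\big(e^{-|v|^2/(8s^2)}-e^{-|v|^2/(2s^2)}\big)H(\rho)(\dd v)=\E\log\frac{|1-\widehat\rho(Z/s)|}{|1-\widehat\rho(Z/(2s))|}\leq\log4 .
$$
Hence $H(\rho)(s<|v|\leq2s)$ is bounded by an absolute constant, and we sum over dyadic shells.

(iii) For $\varepsilon>0$ we have $-\log(\varepsilon+\Psi)=\int_0^\infty(e^{-u(\varepsilon+\Psi)}-e^{-u})u^{-1}\dd u$. Since $\int\check f=f(0)=0$, Fubini's theorem yields
$$
-\int\check f\log(\varepsilon+\Psi)\,\dd\xi=\int_0^\infty e^{-\varepsilon u}\la f,g_u\ra\frac{\dd u}u .
$$
For $\varepsilon\leq1$ we have $|1-e^{-\Psi}|\leq|\Psi|\leq|\varepsilon+\Psi|\leq C(1+|\xi|^2)$. By (i), applied to $g_1$ with $m=1$, we may let $\varepsilon\downarrow0$, first for $f\geq0$ and then in general.
\end{proof}

We state the conservation law for an arbitrary collision intensity $\mu_t$ in place of $r\rho_t$, since this freedom is needed in the next section. We write $\|\cdot\|$ for the total variation norm.

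\begin{prop}\label{prop:rep}
Let $T\in(0,\infty]$. Let $\rho_t$ be probability measures with $\rho_0\neq\delta_0$, and let $\mu_t$ be nonnegative measures with $\int_0^T\|\mu_t\|\dd t<\infty$. Suppose that
\begin{equation}\label{eq:flow}
\rho_t=\rho_0+\int_0^t\big(\mu_u*\rho_u^{*m}-\mu_u\big)\dd u,\qquad 0\leq t\leq T .
\end{equation}
Then for $0\leq t\leq T$ we have $\rho_t\neq\delta_0$ and
\begin{equation}\label{eq:cons}
H(\rho_t)+\int_0^t\mu_u\,\dd u=H(\rho_0).
\end{equation}
Moreover, if $\widehat{\rho_0}(\xi)\in\D$, then $\widehat{\rho_t}(\xi)\in\D$ and $h(\widehat{\rho_t}(\xi))=h(\widehat{\rho_0}(\xi))-\int_0^t\widehat{\mu_u}(\xi)\dd u$. Otherwise $\widehat{\rho_t}(\xi)=\widehat{\rho_0}(\xi)$.
\end{prop}

\begin{proof}
For fixed $\xi$ the function $z(t)=\widehat{\rho_t}(\xi)$ satisfies $z'=-\widehat{\mu_t}(\xi)(1-z^m)$. Therefore
$$
1-z(t)^m=(1-z(0)^m)\exp\Big(m\int_0^tz(u)^{m-1}\widehat{\mu_u}(\xi)\,\dd u\Big).
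$$
If $z(0)\notin\D$, then $z$ is constant. Otherwise $z$ stays in $\D$ and $(h\circ z)'=-\widehat{\mu_t}(\xi)$. By Lemma \ref{lem:H}(i) the second case occurs for a.e.\ $\xi$. Thus $\rho_t\neq\delta_0$, and integration against $\check f$ with $f\in C_c^\infty(\R^d)$ gives \eqref{eq:cons}.
\end{proof}

For a solution $(\rho_t)_{t\geq0}$ to \eqref{eq:main} with $\rho_0\neq\delta_0$ we use the notation
$$
\Gamma_t=\int_0^t\rho_u\,\dd u,\qquad\Lambda(t)=\la r,\Gamma_t\ra,\qquad R_t(\xi)=\int(1-e^{i\xi\cdot v})\,r(v)\,\Gamma_t(\dd v).
$$
Proposition \ref{prop:rep} gives
\begin{equation}\label{eq:rep}
r\Gamma_t\leq H(\rho_0),\qquad h(\phi(t,\xi))=h(\phi_0(\xi))-\Lambda(t)+R_t(\xi)\quad\text{if }\phi_0(\xi)\in\D .
\end{equation}
By Lemma \ref{lem:H}(ii) and $\|\Gamma_t\|=t$ we have, for every $s>0$,
\begin{equation}\label{eq:Rbound}
\int_{|v|\leq s}|1-e^{i\xi\cdot v}|\,r\,\dd\Gamma_t\leq C_1|\xi|s,\qquad\int_{|v|>s}|1-e^{i\xi\cdot v}|\,r\,\dd\Gamma_t\leq2t\sup_{|v|>s}r(v).
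\end{equation}

\begin{rem}
In \cite{GM,MNP} the measure $\mu_t$ is a point mass at the left end of the support of $\rho_t$. Then \eqref{eq:cons} says that $H(\rho_t)$ is a restriction of $H(\rho_0)$, which solves the model. In our setting it says that $\partial_tH(\rho_t)=-r\rho_t$. This equation is still nonlinear, and we need to know how $\rho$ responds to a change of $H(\rho)$.
\end{rem}

\section{A comparison principle for harmonic renewal measures}\label{sec:kato}

In this section absolutely continuous measures are identified with their densities. The following inequality is a nonlinear analogue of Kato's inequality for the Laplacian.

\begin{prop}\label{prop:kato}
Let $f_1,f_2$ be probability densities on $\R^d$ such that $\eta:=H(f_1)-H(f_2)$ is integrable. Then
$$
\int_{\{\eta>0\}}(f_2-f_1)\,\dd v\leq\int_{\{\eta=0\}}|f_1-f_2|\,\dd v .
$$
\end{prop}

We let the mass of $f_1$ collide only where $\eta>0$, and the mass of $f_2$ only where $\eta<0$, and we show by \eqref{eq:mono} that the two densities end up equal. This procedure, like the one in Lemma \ref{lem:approx}, is modelled on toppling in the divisible sandpile of Levine and Peres \cite{LP}.

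Both lemmas below use flows \eqref{eq:flow} of densities $f(\sigma)$, $\sigma\geq0$, in which $\mu$ is a Lipschitz function of the current state and $0\leq\mu\leq f_+$. We solve them by the Picard--Lindel\"of theorem, with $(f_+)^{*m}$ in place of $f^{*m}$. Since $\partial_\sigma f\geq-f_+$, the function $f$ stays nonnegative. Its mass $y$ satisfies $y'=\|\mu\|(y^m-1)$, and so it stays equal to $1$.

\begin{lem}\label{lem:L2}
If, in addition, $f_1,f_2\in L^2$, then $\int_{\{\eta>0\}}(f_2-f_1)\dd v\leq0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:H}(i), $\widehat\eta=h(\widehat{f_1})-h(\widehat{f_2})$ a.e. This function is bounded because $\eta\in L^1$. By the Riemann--Lebesgue lemma, $|h(\widehat{f_j})|\leq2|\widehat{f_j}|$ outside a compact set. Hence $\eta\in L^2$, and Plancherel's theorem together with \eqref{eq:mono} gives
\begin{equation}\label{eq:L2}
\int\eta\,(f_1-f_2)\,\dd v\geq\frac12\int(f_1-f_2)^2\dd v .
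\end{equation}

Consider in $(L^1\cap L^2)^3$ the system
\begin{gather*}
\partial_\sigma f_j=\mu_j*f_j^{*m}-\mu_j\quad(j=1,2),\qquad\partial_\sigma\eta=\mu_2-\mu_1,\\
\mu_1=\min(\eta_+,(f_1)_+),\qquad\mu_2=\min(\eta_-,(f_2)_+),
\end{gather*}
started from the given triple. For a.e.\ $v$ the function $\sigma\mapsto\eta(\sigma,v)$ keeps its sign, and $\partial_\sigma|\eta|=-\mu_1-\mu_2$. It follows that $\int(\|\mu_1\|+\|\mu_2\|)\dd\sigma\leq\|\eta(0)\|$. The inequalities of Young and Gronwall then give $\|f_j(\sigma)\|_{L^2}\leq e^{\|\eta(0)\|}\|f_j(0)\|_{L^2}$. So the solution is global, and as $\sigma\to\infty$ it converges in $L^1$ to a triple $(f_1^\infty,f_2^\infty,\eta^\infty)$ with $f_j^\infty\in L^2$. By Proposition \ref{prop:rep}, $\eta^\infty=H(f_1^\infty)-H(f_2^\infty)$. Thus \eqref{eq:L2} holds for the limiting triple.

The functions $\mu_j(\sigma)$ converge in $L^1$ and their norms are integrable in $\sigma$, so their limits vanish. This means that $\eta^\infty_+f_1^\infty=\eta^\infty_-f_2^\infty=0$ a.e. Hence $\int\eta^\infty(f_1^\infty-f_2^\infty)\dd v\leq0$, and \eqref{eq:L2} forces $f_1^\infty=f_2^\infty$.

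Let $B=\{\eta(0)>0\}$. Outside $B$ we have $\mu_1=0$ at all times, so $f_1$ can only increase there. On $B$ we have $\mu_2=0$ at all times, so $f_2$ can only increase there. Since total mass is conserved,
$$
\int_Bf_1(0)\,\dd v\geq\int_Bf_1^\infty\,\dd v=\int_Bf_2^\infty\,\dd v\geq\int_Bf_2(0)\,\dd v .
$$
This is the claimed inequality.
\end{proof}

\begin{lem}\label{lem:approx}
For every probability density $f$ there are bounded probability densities $f^{(n)}$ such that $\|f^{(n)}-f\|\to0$ and $\|H(f^{(n)})-H(f)\|\to0$.
\end{lem}

\begin{proof}
Let $\varepsilon_n$ be the supremum of $\int_Bf\,\dd v$ over sets $B$ of Lebesgue measure at most $1/n$. Then $\varepsilon_n\to0$, and we take $n$ with $\varepsilon_n<1/6$. Run \eqref{eq:flow} in $L^1$, starting from $f$, with $\mu_\sigma=(f(\sigma)-n)_+$. Put $x(\sigma)=\|\mu_\sigma\|$, so that $x(0)\leq\varepsilon_n$.

The set $B_\sigma=\{f(\sigma)>n\}$ has measure at most $1/n$. By \eqref{eq:flow}, the density $f(\sigma)$ gives mass at most $\varepsilon_n+\int_0^\sigma x$ to every translate of $B_\sigma$. Hence, for a.e.\ $\sigma$,
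$$
x'(\sigma)=\int_{B_\sigma}\mu_\sigma*f(\sigma)^{*m}\,\dd v-x(\sigma)\leq\Big(\varepsilon_n+\int_0^\sigma x-1\Big)x(\sigma).
$$
As long as $\int_0^\sigma x\leq1/3$ we get $x'\leq-x/2$, and therefore $\int_0^\sigma x\leq2\varepsilon_n<1/3$. So these bounds hold for all $\sigma$. Consequently $f(\sigma)$ converges in $L^1$ to a density $f^{(n)}\leq n$ with $\|f^{(n)}-f\|\leq4\varepsilon_n$. By \eqref{eq:cons}, $\|H(f)-H(f^{(n)})\|\leq2\varepsilon_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kato}]
Take $f_j^{(n)}$ from Lemma \ref{lem:approx} and put $\eta_n=H(f_1^{(n)})-H(f_2^{(n)})$. Then $\eta_n\to\eta$ in $L^1$, and a.e.\ along a subsequence. Lemma \ref{lem:L2} gives
$$
\int_{\{\eta_n>0,\ \eta\neq0\}}(f_2-f_1)\,\dd v\leq\int_{\{\eta=0\}}|f_1-f_2|\,\dd v+\sum_{j=1,2}\|f_j^{(n)}-f_j\| .
$$
We conclude by dominated convergence.
\end{proof}

The passage from such an inequality to an $L^1$ estimate is familiar from the theory of conservation laws, compare \cite{CTar}.

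\begin{cor}\label{cor:contr}
Let $r$ be a Borel function which is positive and finite a.e., and let $(f^1_t)_{t>0}$ and $(f_t^2)_{t>0}$ be $L^1$-continuous families of probability densities. Let $w_0\in L^1$ and $w_t=w_0+\int_0^t(f_u^2-f_u^1)\dd u$. Suppose that for every $t>0$
$$
H(f_t^1)-H(f_t^2)=r\,w_t\in L^1 .
$$
Then $\|(w_t)_+\|$ and $\|(w_t)_-\|$ are nonincreasing on $[0,\infty)$. In particular, $w_0=0$ implies $f^1_t=f^2_t$ for all $t>0$.
\end{cor}

\begin{proof}
For a.e.\ $v$ the function $t\mapsto w_t(v)$ is absolutely continuous, so its derivative $f^2_t(v)-f^1_t(v)$ vanishes a.e.\ on its zero set. Hence, by Proposition \ref{prop:kato}, for a.e.\ $t$
$$
\frac{\dd}{\dd t}\|(w_t)_+\|=\int_{\{w_t>0\}}(f_t^2-f_t^1)\,\dd v\leq\int_{\{w_t=0\}}|f^1_t-f^2_t|\,\dd v=0 .
$$
Exchanging the two families gives the statement for $(w_t)_-$.
\end{proof}

\section{Convergence of rescaled solutions}\label{sec:conv}

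Fix $k$ as in $(R)$ and an admissible exponent $\Psi$ with its subspace $E$. The laws $g_u$ are carried by $E$, so $\Psi(\xi)$ depends only on the projection of $\xi$ onto $E$. If $\Psi(\xi)=0$, then $U_\Psi$ is carried by $\{v:\xi\cdot v\in2\pi\Z\}$, which is possible only for $\xi\perp E$. Thus $\Psi$ vanishes exactly on the Lebesgue null set $E^\perp$.

\begin{prop}\label{prop:conv}
For $n\geq1$ let $(\rho^n_t)_{t\geq0}$ be a solution to \eqref{eq:main} with a rate $r_n:\R^d\to(0,\infty]$. Assume that
\begin{itemize}
\item[(A)] $c_n(1-\widehat{\rho_0^n})\to\Psi$ pointwise for some $c_n>0$;
\item[(B)] $r_n\to k$ uniformly on $\{|v|\geq\varepsilon\}$ for every $\varepsilon>0$;
\item[(C)] $\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\int_{|v|\leq\varepsilon}r_n^{-1}\,\dd H(\rho_0^n)=0$.
\end{itemize}
Then, for every $t>0$, $\rho^n_t$ converges weakly to a law $\rho_t$ with a density on $E$. The family $(\rho_t)_{t>0}$ is the unique solution to \eqref{eq:main} with $r=k$ that consists of such laws and satisfies
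\begin{equation}\label{eq:star}
H(\rho_t)+k\int_0^t\rho_u\,\dd u=\frac1mU_\Psi\qquad\text{on }\R^d\setminus\{0\},\quad t>0 .
\end{equation}
Moreover, $\ell_n(t):=\int_0^t\la r_n,\rho^n_u\ra\dd u-\frac1m\log c_n-h_0$ converges to a finite limit $\ell(t)$, we have $\ell(t)-\ell(s)=\int_s^t\la k,\rho_u\ra\dd u$ for $0<s<t$, and
\begin{equation}\label{eq:limF}
h(\widehat{\rho_t}(\xi))=-\tfrac1m\log\Psi(\xi)-\ell(t)+R_t(\xi),\qquad\xi\notin E^\perp .
\end{equation}
Here $R_t(\xi)=\int_0^t\la(1-e^{i\xi\cdot v})k,\rho_u\ra\dd u$ tends to $0$ as $\xi\to0$ and also as $t\downarrow0$.
\end{prop}

We need the following variant of L\'evy's continuity theorem.

\begin{lem}\label{lem:levy}
Let $\nu_n$ be probability measures.
\begin{itemize}
\item[(i)] If $(\widehat{\nu_n})^m\to1$ a.e., then $\nu_n\to\delta_0$ weakly.
\item[(ii)] If $\widehat{\nu_n}\to\varphi$ outside $E^\perp$, and $\varphi(\xi)^m\to1$ as $\xi\to0$ outside $E^\perp$, then $\nu_n$ converges weakly to a probability measure.
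\end{itemize}
\end{lem}

\begin{proof}
We have $\la e^{-\delta^2|v|^2/2},\nu_n^{*m}\ra=\E\,\widehat{\nu_n}(\delta Z)^m$. So $\nu_n^{*m}\to\delta_0$ in case (i), and $(\nu_n^{*m})$ is tight in case (ii). Both properties pass to $\nu_n$, because $\nu_n(e\cdot v>x)^m\leq\nu_n^{*m}(e\cdot v>mx)$ for every vector $e$ and every $x>0$. In case (ii) all limit points have the same characteristic function.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
Let $\Gamma^n_t$ and $R^n_t$ be defined as in Section \ref{sec:rep}, and write $\phi^n_t=\widehat{\rho^n_t}$. Since $\Psi$ is unbounded, $c_n\to\infty$, and so $\phi_0^n\to1$. For fixed $\xi\notin E^\perp$ and large $n$, the number $\phi_0^n(\xi)$ is close to $1$ and different from $1$. By \eqref{eq:rep} and \eqref{eq:hat1},
\begin{equation}\label{eq:preF}
h(\phi^n_t(\xi))=-\tfrac1m\log\Psi(\xi)-\ell_n(t)+R^n_t(\xi)+o(1),\qquad n\to\infty,
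\end{equation}
where the error does not depend on $t$. Further, \eqref{eq:rep} and (C) give
\begin{equation}\label{eq:noconc}
\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\Gamma^n_t(|v|\leq\varepsilon)=0,\qquad t>0 .
\end{equation}

\smallskip\noindent
{\sc Step 1: subsequential limits.} The maps $t\mapsto\Gamma^n_t$ are $1$-Lipschitz in total variation, and the functions $\ell_n$ are nondecreasing. Hence every subsequence has a further subsequence along which, for all $t>0$, $\Gamma^n_t\to\Gamma_t$ vaguely and $\ell_n(t)\to\ell(t)\in[-\infty,\infty]$. By \eqref{eq:noconc}, $\Gamma_t(\{0\})=0$. By (B) and \eqref{eq:Rbound},
$$
R^n_t(\xi)\to R_t(\xi):=\int(1-e^{i\xi\cdot v})\,k\,\dd\Gamma_t ,
$$
and the bounds \eqref{eq:Rbound} hold for the limit, with $r=k$. They show that $R_t(\xi)\to0$ as $\xi\to0$ and as $t\downarrow0$.

We claim that $\ell(t)$ is finite. If $\ell(t)=+\infty$, then \eqref{eq:preF} and \eqref{eq:hlow} give $\limsup_n\Re\phi^n_t\leq-c_0$ a.e. By Fatou's lemma this contradicts $\E\phi^n_t(Z)>0$. If $\ell(t)=-\infty$, then \eqref{eq:preF} and \eqref{eq:hbound} give $(\phi^n_u)^m\to1$ a.e.\ for every $u\leq t$. By Lemma \ref{lem:levy}(i), $\rho^n_u\to\delta_0$ for all these $u$, which contradicts \eqref{eq:noconc}.

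Thus $h(\phi^n_t(\xi))$ has a finite limit for $\xi\notin E^\perp$. By \eqref{eq:mono}, $\phi^n_t(\xi)$ converges to a point $\varphi_t(\xi)$. This point lies in $\D$, and $h(\varphi_t(\xi))$ equals the right-hand side of \eqref{eq:limF}. The latter tends to infinity as $\xi\to0$, so $\varphi_t(\xi)^m\to1$. By Lemma \ref{lem:levy}(ii), $\rho^n_t$ converges weakly to a law $\rho_t$. This law satisfies \eqref{eq:limF} and differs from $\delta_0$. By dominated convergence, $\Gamma_t=\int_0^t\rho_u\dd u$.

\smallskip\noindent
{\sc Step 2: the limit is a solution.} Integrate \eqref{eq:limF} against $\check f$, where $f\in C_c^\infty(\R^d\setminus\{0\})$. The constant $\ell(t)$ drops out, and Lemma \ref{lem:H} gives \eqref{eq:star}. In particular $\rho_t\leq U_\Psi/m$ outside the origin. Since $\Gamma_t(\{0\})=0$, the law $\rho_s$ has a density on $E$ for a.e.\ $s$.

Take such an $s$ and any $t>s$. By Fatou's lemma,
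$$
\beta:=\ell(t)-\ell(s)-\int_s^t\la k,\rho_u\ra\,\dd u\geq0 .
$$
Subtracting the identities \eqref{eq:limF} at times $s$ and $t$ we find
\begin{equation}\label{eq:diff}
h(\widehat{\rho_s}(\xi))=h(\widehat{\rho_t}(\xi))+\beta+\int_s^t\widehat{k\rho_u}(\xi)\,\dd u,\qquad\xi\notin E^\perp .
\end{equation}
In other words, $H(\rho_s)=H(\rho_t)+\beta\delta_0+\int_s^tk\rho_u\dd u$. The left-hand side has no atom at the origin. Therefore $\beta=0$ and $\rho_t(\{0\})=0$. As $s$ may be arbitrarily small, every $\rho_t$ has a density on $E$, and \eqref{eq:diff} holds with $\beta=0$ for all $0<s<t$. By \eqref{eq:mono} the function $t\mapsto\widehat{\rho_t}(\xi)$ is locally absolutely continuous. Differentiating \eqref{eq:diff} gives
$$
\partial_t\widehat{\rho_t}=-\big(1-(\widehat{\rho_t})^m\big)\widehat{k\rho_t}
$$
outside $E^\perp$. The integrated form extends to all $\xi$ by continuity, so $(\rho_t)_{t>0}$ solves \eqref{eq:main} with $r=k$.

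\smallskip\noindent
{\sc Step 3: uniqueness.} Let two solutions with densities $f^1_t$ and $f^2_t$ on $E$ satisfy \eqref{eq:star}. Then
$$
H(f_t^1)-H(f^2_t)=k\,w_t,\qquad w_t=\int_0^t(f^2_u-f^1_u)\,\dd u .
$$
This function is integrable near the origin because both measures $H(f^j_t)$ are locally finite. It is integrable elsewhere because $k$ is bounded there. Corollary \ref{cor:contr}, applied in the space $E$, gives $f^1=f^2$. So all subsequential limits of $(\rho^n_t)$ coincide. By \eqref{eq:limF} the same is true for $\ell_n(t)$, and the whole sequences converge.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

Assume $(R)$ and let $(\rho_t)_{t\geq0}$ be a solution with $\rho_0\neq\delta_0$. For $T>0$ let $\rho^T_t$ be the image of $\rho_{tT}$ under the map $v\mapsto v/b(T)$. Then $(\rho^T_t)_{t\geq0}$ solves \eqref{eq:main} with the rate $r_T(v)=T\,r(b(T)v)$. We denote the associated quantities by $\phi^T_t$, $\Gamma^T_t$ and $R^T_t$. The next lemma allows us to apply Proposition \ref{prop:conv}.

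\begin{lem}\label{lem:check}
\begin{itemize}
\item[(i)] For any $T_n\to\infty$ the solutions $(\rho^{T_n}_t)$ satisfy {\rm(B)} and {\rm(C)}, and hence \eqref{eq:noconc}.
\item[(ii)] Every strictly stable exponent is admissible, and $E$ is the linear span of the support of $g_1$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Condition (B) follows from the uniform convergence theorem for regularly varying functions of negative index \cite[Theorem 1.5.2]{BGT}. By Potter's bounds \cite[Theorem 1.5.6]{BGT} there is $x_0$ such that $1/r_T(v)\leq C|v|^{a/2}$ for large $T$ and $x_0/b(T)\leq|v|\leq1$. For $|v|\leq x_0/b(T)$ we have $1/r_T(v)\leq C/T$. Thus Lemma \ref{lem:H}(ii) gives, for $\varepsilon\leq1$,
$$
\int_{|v|\leq\varepsilon}r_T^{-1}\,\dd H(\rho_0^T)\leq C\varepsilon^{a/2}+\frac CT\,H(\rho_0)(|v|\leq x_0).
$$

(ii) The exponent is clearly unbounded. Let $v_0+E_0$ be the affine hull of the support of $g_1$, with $v_0\perp E_0$. If $\Re\Psi(\xi)=0$, then by homogeneity $\xi\cdot v$ is constant $g_1$-a.s. Hence $\Re\Psi(\xi)\geq c|\xi|^\gamma$ on $E_0$, and $g_1$ has a density on $v_0+E_0$ (it is a point mass if $E_0=\{0\}$). The law $g_u$ is the image of $g_1$ under $v\mapsto u^{1/\gamma}v$. If $v_0=0$, then $U_\Psi$ has a density on $E_0$. Otherwise the integration in $u$ produces a density on $\R v_0\oplus E_0$.
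\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levy}]
{\sc Existence.} Take $\rho^n_0=g_{1/n}$, $c_n=n$ and $r_n=\min(k,\kappa_n)$, where $\kappa_n\to\infty$ so fast that $H(\rho^n_0)(|v|\leq1)/\kappa_n\to0$. Conditions (A) and (B) are clear. Condition (C) follows from $1/r_n\leq C|v|^a+1/\kappa_n$ and Lemma \ref{lem:H}(ii). Let $(\rho^\Psi_t)$ be the limit given by Proposition \ref{prop:conv}.

Suppose that $\ell(0+)>-\infty$. Then $\int_0^1\la k,\rho^\Psi_u\ra\dd u<\infty$, so $\rho^\Psi_t$ converges in total variation, as $t\downarrow0$, to a law $\nu$ with a density on $E$. By \eqref{eq:limF}, $\log\Psi=-mh(\widehat\nu)-m\ell(0+)$ outside $E^\perp$. The Riemann--Lebesgue lemma then shows that $\Psi$ is bounded, a contradiction. So $\ell(0+)=-\infty$. By \eqref{eq:limF} and Lemma \ref{lem:levy}(i), $\rho^\Psi_t\to\delta_0$ as $t\downarrow0$. Now \eqref{eq:hat1} gives
$$
e^{-m(\ell(t)+h_0)}\big(1-\widehat{\rho^\Psi_t}\big)\to\Psi,\qquad t\downarrow0,
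$$
outside $E^\perp$, while on $E^\perp$ both sides vanish.

\smallskip\noindent
{\sc Uniqueness.} Let $(\rho_t)_{t>0}$ be any solution with $r=k$ and $c(t)(1-\widehat{\rho_t})\to\Psi$. The solutions $\rho^n_t=\rho_{t+1/n}$, with $r_n=k$, satisfy (A) and (B). They satisfy (C) by Lemma \ref{lem:H}(ii). Hence $\rho_t=\lim_n\rho^n_t=\rho^\Psi_t$.

\smallskip\noindent
{\sc The converse.} Let $(\rho_t)_{t>0}$ be a solution with $r=k$ that consists of absolutely continuous laws and tends to $\delta_0$ as $t\downarrow0$. Put $\Gamma=\int_0^1\rho_u\dd u$. Applying \eqref{eq:Rbound} from the initial time $s$ and letting $s\downarrow0$, we see that $R(\xi)=\int(1-e^{i\xi\cdot v})k\,\dd\Gamma$ converges absolutely and is continuous. For $\xi\neq0$, Proposition \ref{prop:rep} gives
$$
h(\widehat{\rho_s}(\xi))-\int_s^1\la k,\rho_u\ra\,\dd u\to h(\widehat{\rho_1}(\xi))-R(\xi),\qquad s\downarrow0 .
$$
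By \eqref{eq:hat1} this means that $c(s)(1-\widehat{\rho_s})\to\Psi$ for a suitable positive $c$, where $\Psi(0)=0$ and
$$
\log\Psi=-mh(\widehat{\rho_1})+mR\qquad\text{on }\R^d\setminus\{0\}.
$$
The function $\Psi$ is continuous and is a limit of compound Poisson exponents, so it is a L\'evy exponent. By Lemma \ref{lem:H}, $U_\Psi=m(H(\rho_1)+k\Gamma)$ outside the origin, and this measure is absolutely continuous. If $\Psi$ were bounded, then $\Re R=\int(1-\cos\xi\cdot v)k\,\dd\Gamma$ would be bounded. Averaging over $\xi=xZ$ and letting $x\to\infty$ would give $\la k,\Gamma\ra<\infty$. Then $\rho_s$ would converge in total variation to an absolutely continuous law as $s\downarrow0$, which is false. So $\Psi$ is admissible, and part (i) is proved.

Part (ii) follows from Proposition \ref{prop:conv} and Lemma \ref{lem:check}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
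{\sc Proof of part (ii).} By Lemma \ref{lem:check}, Proposition \ref{prop:conv} applies to $(\rho^{T_n}_t)$ for every sequence $T_n\to\infty$, with $c_n=c(b(T_n))$. Hence, as $T\to\infty$,
\begin{equation}\label{eq:final}
\rho^T_t\to\rho^\Psi_t\quad(t>0),\qquad\Lambda(T)-\tfrac1m\log c(b(T))-h_0\to\ell(1).
\end{equation}
Put $\rho_\infty=\rho^\Psi_1$. Since $U_{c\Psi}=U_\Psi$ for $c>0$, the characterization \eqref{eq:star} shows that $\rho_\infty$ depends only on $N$, $k$ and the ray of $\Psi$. Since $b(tT)/b(T)\to t^{1/a}$, the first limit in \eqref{eq:final} also yields
\begin{equation}\label{eq:ss}
\widehat{\rho^\Psi_t}(\xi)=w_\infty(t^{1/a}\xi).
\end{equation}
By \eqref{eq:limF} and \eqref{eq:hat1},
$$
1-\widehat{\rho^\Psi_t}(\xi)=\big(e^{m(\ell(t)+h_0)}+o(1)\big)\Psi(\xi),\qquad\xi\to0 .
$$
For $t=1$ this is the claimed expansion, with $c_\infty=e^{m(\ell(1)+h_0)}$. Comparing with \eqref{eq:ss} we get $\ell(t)=\ell(1)+\frac\gamma{am}\log t$. On the other hand $\ell'(t)=\la k,\rho^\Psi_t\ra=\la k,\rho_\infty\ra/t$. Hence $\la k,\rho_\infty\ra=\gamma/(am)$.

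\smallskip\noindent
{\sc Proof of part (i).} It remains to prove that $(H_\gamma)$ is necessary. Suppose that $\phi(t,\cdot/s(t))\to w=\widehat\pi$, where $\pi\neq\delta_0$. For large $t$ the equation $\la e^{-|v|/\tilde s},\rho_t\ra=\la e^{-|v|},\pi\ra$ has a unique root $\tilde s(t)$. This root is continuous in $t$ and asymptotic to $s(t)$. So we may assume that $s$ is continuous.

We first show that
\begin{equation}\label{eq:sb}
\liminf_{t\to\infty}s(t)/b(t)>0 .
\end{equation}
Otherwise $\rho^T_1\to\delta_0$ along a sequence $T=T_n\to\infty$. By \eqref{eq:rep}, for all $u\leq1$ and a.e.\ $\xi$,
$$
\Re h(\phi^T_u(\xi))\geq\Re h(\phi^T_1(\xi))-\Re R^T_1(\xi).
$$
The right-hand side tends to $+\infty$ by \eqref{eq:hat1} and \eqref{eq:Rbound}. By Lemma \ref{lem:levy}(i), $\rho^T_u\to\delta_0$ for all $u\leq1$. This contradicts \eqref{eq:noconc}, and \eqref{eq:sb} follows. In particular $s(t)\to\infty$.

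Next we apply \eqref{eq:rep} at the point $\xi/s(t)$. By \eqref{eq:sb}, (B) and \eqref{eq:Rbound}, the term $R_t(\xi/s(t))=R^t_1(\xi b(t)/s(t))$ is uniformly small when $|\xi|$ is small and $t$ is large. In the same range $\phi_0(\xi/s(t))$ and $\phi(t,\xi/s(t))$ are both close to $1$. Hence \eqref{eq:hat1} gives
\begin{equation}\label{eq:tail}
e^{m\Lambda(t)}\big(1-\phi_0(\xi/s(t))\big)=\big(1-\phi(t,\xi/s(t))\big)\big(1+\epsilon(t,\xi)\big),
\end{equation}
where $\lim_{\delta\downarrow0}\limsup_{t\to\infty}\sup_{|\xi|\leq\delta}|\epsilon(t,\xi)|=0$. (If $\phi_0(\xi/s(t))=1$, both sides vanish by Proposition \ref{prop:rep}.)

For a characteristic function $\varphi\not\equiv1$ and $\delta>0$ put
$$
\varphi^{[\delta]}(\xi)=\frac{1-\varphi(\delta\xi)}{\max_{|\zeta|\leq1}|1-\varphi(\delta\zeta)|}.
$$
By subadditivity, $|\varphi^{[\delta]}(\xi)|\leq(1+|\xi|)^2$. Since $\phi(t,\cdot/s(t))\to w$ locally uniformly, \eqref{eq:tail} implies that for every $x\geq1$
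$$
\lim_{\delta\downarrow0}\,\limsup_{t\to\infty}\,\sup_{|\xi|\leq x}\big|\phi_0^{[\delta/s(t)]}(\xi)-w^{[\delta]}(\xi)\big|=0 .
$$
As $t$ runs over a half-line, $\delta/s(t)$ takes all sufficiently small positive values. Thus $\phi_0^{[\theta]}$ satisfies the Cauchy criterion as $\theta\downarrow0$, locally uniformly. Its limit $\Psi$ is a L\'evy exponent with $\max_{|\zeta|\leq1}|\Psi(\zeta)|=1$. Passing to the limit in the identity
$$
\phi_0^{[\theta]}(\sigma\xi)=\phi_0^{[\theta\sigma]}(\xi)\max_{|\zeta|\leq\sigma}|\phi_0^{[\theta]}(\zeta)|
$$
we get $\Psi(\sigma\xi)=q(\sigma)\Psi(\xi)$, where $q(\sigma)=\max_{|\zeta|\leq\sigma}|\Psi(\zeta)|$. The function $q$ is multiplicative and monotone, $q(0+)=0$, and $q(\sigma)\leq(1+\sigma)^2$. Hence $q(\sigma)=\sigma^\gamma$ with $\gamma\in(0,2]$, and $(H_\gamma)$ holds.

\smallskip\noindent
{\sc Proof of part (iii).} Every strictly stable $\Psi$ occurs in part (ii): take $\rho_0=g_1$ and $r=\min(k,1)$. By \eqref{eq:ss} the corresponding $w_\infty$ defines a self-similar solution, and its expansion at the origin determines the ray of $\Psi$. Conversely, let $\widehat{\rho_t}(\xi)=w(t^{1/a}\xi)$, $t>0$, be a solution with $r=k$. Then $w\not\equiv1$, because $k(0)=\infty$. Rescaled by $t^{1/a}$, the solution $(\rho_{1+t})_{t\geq0}$ converges to $\rho_1$. By parts (i) and (ii), $w=w_\infty$ for some strictly stable $\Psi$.
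\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smol}]
Let $d=m=1$ and $r(x)=k(x)=|x|^{-a}$, so that $h_0=0$. Equation \eqref{eq:smol} reads
$$
\partial_tf_t=(rf_t)*f_t-n(t)\,rf_t-\la r,f_t\ra f_t,
$$
and it implies $n'=-n\la r,f_t\ra$. We use the change of time that is customary for kernels of the form $r(x)+r(y)$, see \cite{Leyvraz}. Put $\tau(t)=\int_0^tn(u)\dd u$ and $\rho_{\tau(t)}=f_t/n(t)$. Then $(\rho_\tau)$ solves \eqref{eq:main} for $\tau<\tau(\infty)$, and
\begin{equation}\label{eq:time}
n(t)=n(0)e^{-\Lambda(\tau(t))},\qquad t=\frac1{n(0)}\int_0^{\tau(t)}e^{\Lambda(u)}\dd u .
\end{equation}
Testing \eqref{eq:main} with the functions $\min(r,j)$, which are nonincreasing on $(0,\infty)$, shows that $\la r,\rho_\tau\ra\leq\la r,\rho_0\ra$. Hence $\tau(\infty)=\infty$ by \eqref{eq:time}, and Theorem \ref{thm:main} applies.

The compound Poisson laws with exponents $c(s)(1-\phi_0(\cdot/s))$ live on $[0,\infty)$, so their convergence can be tested by Laplace transforms. Therefore $(H_\gamma)$ holds if and only if $\gamma\leq1$ and $q\mapsto\la1-e^{-qx},\rho_0\ra$ is regularly varying at $0$ with index $\gamma$. In that case $\Psi$ is a positive multiple of $(-i\xi)^\gamma$. By Karamata's Tauberian and monotone density theorems \cite[\S1.7]{BGT}, this condition is equivalent to \eqref{eq:rv}. This proves the first assertion. We take $s(t)=\tau(t)^{1/a}$ and $F_{a,\gamma}=\rho_\infty$.

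By \eqref{eq:final}, $e^{\Lambda(\tau)}\sim c_\infty c(\tau^{1/a})$, and this function is regularly varying with index $\gamma/a$ by $(H_\gamma)$. By \eqref{eq:time} and Karamata's theorem, $t$ is a regularly varying function of $\tau$ with index $1+\gamma/a$. So $s$ is regularly varying with index $1/(a+\gamma)$.

If $M<\infty$, we may take $c(s)=s$ and $\Psi(\xi)=-i\xi M/n(0)$. Then $w_\infty$ is differentiable at $0$. Since $\rho_\infty$ lives on the half-line, it has the finite mean $\bar x=c_\infty M/n(0)$. Finally, \eqref{eq:time} gives $n(t)s(t)\to n(0)/c_\infty=M/\bar x$ and $t\sim\frac{a\bar x}{(1+a)M}s(t)^{1+a}$.
\end{proof}

\begin{rem}
The contraction also gives a rate. Let $r=k$, let $\rho_0$ be absolutely continuous, and let $\Psi$ be strictly stable with $E=\R^d$. Suppose that $w_0=(H(\rho_0)-U_\Psi/m)/k$ is integrable. Then \eqref{eq:cons}, \eqref{eq:star} and Corollary \ref{cor:contr} yield
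$$
\Big\|\frac1t\int_0^t(\rho_u-\rho^\Psi_u)\,\dd u\Big\|\leq\frac{2\|w_0\|}t,\qquad t>0 .
$$
The solution $\rho_u=\rho^\Psi_{1+u}$ shows that the order $1/t$ cannot be improved. For example, if $N=2$, $k(x)=|x|^{-a}$ and $\rho_0$ is the standard exponential law, then $w_0(x)=-x^{a-1}e^{-x}$ on $(0,\infty)$.
\end{rem}

\end{document}
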